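\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator*{\EX}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\leak}{leak}
\newcommand{\R}{\mathbb R}
\newcommand{\fcap}{\mathrm{cap}}
\newcommand{\fdem}{\mathrm{dem}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\down}{\mathrm{down}}
\newcommand{\SC}{\mathsf{SparsestCut}}
\newcommand{\CS}{\mathsf{ClosedSet}}

\title{A $(\log n)^{1/3-\varepsilon}$ hardness for sparsest cut, via minimum $st$-cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

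\begin{document}
\maketitle

\begin{abstract}
We prove that for every fixed $\varepsilon>0$, Sparsest Cut with general demands cannot be
approximated within factor $(\log n)^{1/3-\varepsilon}$, unless NP has randomized
subexponential-time algorithms. The same holds for Sparsest $st$-Cut.
The best approximation known is $O(\sqrt{\log n})$, whereas earlier hardness results excluded
only constant factors, or a power of $\log\log n$ under a strengthened unique games conjecture.

The proof amplifies an arbitrarily small constant gap, which we take from Khot's quasi-random PCP.
Taking it from a recent preprint of OpenAI instead weakens the assumption to NP having no
quasi-polynomial-time algorithms.
The same construction yields an unconditional $(\log n)^{1/3-\varepsilon}$ integrality gap for
sum-of-squares relaxations of degree $2^{(\log n)^{\Omega(\varepsilon)}}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

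For three decades, approximation algorithms for the sparsest cut problem have been obtained by
embedding a metric into $\ell_1$, and on general graphs they all lose a power of $\log n$.
The limits of the underlying relaxations are by now known precisely.
Much less is known about whether every efficient algorithm must incur such a loss.
We show that it must, and that the optimal exponent lies between $1/3$ and $1/2$.

\paragraph{Sparsest cut.}
An instance $G=(V,\fcap,\fdem)$ has $n=|V|$ vertices, and a non-negative capacity and demand for
every pair of them. We view a cut as a function $f:V\to\{0,1\}$, and write $\fcap(f)$ and
$\fdem(f)$ for the total capacity and demand of the pairs that it separates.
The problem $\SC$ asks for a cut minimizing the sparsity $\fcap(f)/\fdem(f)$.
In $st$-$\SC$, introduced by Krauthgamer and Wagner \cite{KW14}, the cut must also separate two
given vertices $s$ and $t$.

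\paragraph{Approximation algorithms.}
Linear programming gives an $O(\log n)$-approximation for $\SC$ \cite{LLR95,AR98} and for
$st$-$\SC$ \cite{KW14}. Building on \cite{ARV09,ALN08}, Chang, Naor and Ren \cite{CNR25} obtained
an $O(\sqrt{\log n})$-approximation for $\SC$ from the Goemans--Linial semidefinite program.
This matches the integrality gap found by Naor and Young \cite{NY18}.

\paragraph{Hardness of approximation.}
The known lower bounds are exponentially smaller.
The problem is APX-hard \cite{CK09}, and NP-hard to approximate within any factor below $17/16$
\cite{GTW13}. The unique games conjecture excludes every constant factor \cite{CKKRS06,KV15}, and
a quantitatively stronger conjecture gives hardness $\Omega(\sqrt{\log\log n})$ \cite{CKKRS06}.
Two recent preprints of OpenAI announce a proof of the unique games conjecture \cite{Ope26a}, and
NP-hardness of every constant factor even for uniform demands \cite{Ope26b}.

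\paragraph{Results.}
Our main result, Theorem~\ref{thm:main}, is that $\SC$ and $st$-$\SC$ admit no
$(\log n)^{1/3-\varepsilon}$-approximation, even in quasi-polynomial time, unless satisfiability
of formulas of size $m$ can be decided in randomized time $2^{m^\gamma}$ for every $\gamma>0$.
The only PCP ingredient is Khot's theorem \cite{Kho06}, used as a black box.
If \cite{Ope26b} is used in its place, such an approximation would put NP in
quasi-polynomial time.
Theorem~\ref{thm:sos} gives the same factor unconditionally for the sum-of-squares hierarchy.

Technically, the reduction passes through \emph{minimum} $st$-cuts.
For a parameter $k$ we build a network $H$ whose minimum $st$-cut has capacity $1$.
In the YES case, some minimum $st$-cut separates a constant amount of demand.
In the NO case, every cut $f$ satisfies
\begin{equation}\label{eq:intro}
  \fdem(f)\le \frac6k\,\Delta(f)+(\log k)^{O(1)}\bigl(\fcap(f)-\Delta(f)\bigr),
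  \qquad\text{where }\Delta(f):=|f(t)-f(s)|.
\end{equation}
This gives no useful gap in sparsity, since a cut may separate much demand by paying a little
more than the minimum. We therefore replace every edge by a copy of $H$, and repeat $k$ times.
A minimum cut now collects demand at all $k$ levels and pays for its capacity once.
In the NO case, every level that contributes substantial demand increases the capacity,
and the gap becomes nearly $k$.

Most of the work is to obtain \eqref{eq:intro} with $\log|V(H)|$ close to $k^2$,
so that $\log n$ is close to $k^3$.
Minimum $st$-cuts correspond to closed sets in a directed graph, and we amplify a gap for closed
sets by alternating conjunctions and disjunctions.
One round turns a small constant gap into a near-perfect one.
A second round, applied to this near-perfect gap, produces the exponent $2$.

\paragraph{Related Work.}
Recursive edge replacement was used to amplify hardness of $\SC$, up to factor $2$, by Gupta,
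Talwar and Witmer \cite{GTW13}. Our analysis of it is a form of the coarse differentiation argument
of Lee and Raghavendra \cite{LR10}.
Khot's PCP was previously used to rule out an approximation scheme for uniform demands \cite{AMS11}.

The idea of testing long conjunctions of predicates for monotonicity, including against the
constant-true predicate, is taken from \cite{Ope26b}, where the demands are also built from rare
predicates. That paper analyzes conjunctions by an entropy argument.
We instead use an $L_1$-to-$L_2$ inequality, which tensorizes in the manner of hypercontractive
inequalities \cite{Bec75}. Disjunctions are handled by a Poisson analogue of Talagrand's
isoperimetric inequality \cite{Tal93}, derived from a standard covariance identity
(see \cite{LP17}).

\section{Basic machinery for closed sets}\label{sec:basic}

This section defines the problem we reduce from and the two operations used to amplify its gap.
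The proofs appear in Appendix~\ref{app:proofs}.

Let $X$ be a finite set and let $\nu$ be a probability measure on $X\times X$,
whose elements we call \emph{arcs}. For $S\subseteq X$, put
\[ \leak(S):=\nu\{(x,y): x\in S,\ y\notin S\}. \]
The set $S$ is \emph{closed} if $\leak(S)=0$.
We write $\nu^+$ for the distribution of the head $y$ of a random arc $(x,y)\sim\nu$.
It helps to think of the elements as predicates and of the arcs as implications.

\subsection{The starting problem}

\begin{definition}\label{def:source}
Fix $c\in(0,1)$. An instance of $\CS_c$ consists of a finite set $X$, rational probability measures
$\beta,\rho$ on $X$ and $\nu$ on $X\times X$, and rationals $p,q\in[c,1]$.
The goal is to distinguish between the following cases.
\begin{itemize}
\item YES: some closed set $Z$ has $\beta(Z)=p$ and $\rho(Z)\le q$.
\item NO: every set $S$ with $\leak(S)\le c$ and $|\beta(S)-p|\le c$ has $\rho(S)\ge q+c$.
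\end{itemize}
\end{definition}

Either of the next two results implies that this problem is hard.

\begin{theorem}[Khot \cite{Kho06}]\label{thm:khot}
For every $\gamma>0$ there are an integer $d$, constants $0<b<a<1$, and a randomized reduction
that maps a formula of size $m$, in time $2^{O(m^\gamma)}$, to a set $R$ and a list of
$d$-tuples from $R$, such that with high probability the following holds.
If the formula is satisfiable, some set of $|R|/2$ elements contains at least an $a$ fraction of
the tuples. Otherwise, every such set contains at most a $b$ fraction of them.
\end{theorem}

\begin{theorem}[OpenAI \cite{Ope26b}; see {\cite[Lemma 3]{Bon26}}]\label{thm:openai}
Let $a=1/40000$. There are an integer $W$ and a polynomial-time reduction from 3SAT to graphs with
non-negative rational edge weights of total at most $W$, such that the following holds.
If the formula is satisfiable, some cut of weight at most $1$ has at least an $a$ fraction of the
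vertices on each side. Otherwise, every cut with at least an $a/2$ fraction of the vertices on each
side has weight at least $3$.
\end{theorem}

The second statement is obtained by fixing a large constant gap in the cited reduction.
Since its sources are preprints, we keep its consequences separate.

\begin{proposition}\label{prop:source}
\leavevmode
\begin{enumerate}
\item[(a)] For every $\gamma>0$ there are $c>0$ and a randomized reduction from 3SAT to $\CS_c$
that runs in time $2^{O(m^\gamma)}$.
\item[(b)] Given Theorem~\ref{thm:openai}, there are $c>0$ and a polynomial-time algorithm that
maps a formula to a list of instances of $\CS_c$. If the formula is satisfiable then one of them is
a YES instance, and otherwise all of them are NO instances.
\end{enumerate}
\end{proposition}

\subsection{Sound systems}

\begin{definition}\label{def:sound}
A \emph{system} $(X,\beta,\theta,\nu)$ consists of a finite set $X$, probability measures $\beta$
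on $X$ and $\nu$ on $X\times X$, and a nonzero finite measure $\theta$ on $X$.
Its \emph{mass} is $\theta(X)$.
For $A>0$ and $K\ge1$, the system is \emph{$(A,K)$-sound} if for all $S\subseteq X$ and
$\varphi:X\to\R_{\ge0}$,
\begin{equation}\label{eq:sound}
  \sum_{x\in S}\beta(x)\varphi(x)\le A\norm{\varphi}_2\,\theta(S)+K\norm{\varphi}_\infty\leak(S),
\end{equation}
where $\norm{\varphi}_2^2=\sum_x\beta(x)\varphi(x)^2$.
\end{definition}

For a closed set $S$, soundness says exactly that $\sqrt{\beta(S)}\le A\,\theta(S)$.
The test function $\varphi$ makes this statement robust, in a form that is preserved by products.

\begin{lemma}\label{lem:criterion}
If every $S\subseteq X$ satisfies $\sqrt{\beta(S)}\le A\,\theta(S)$ or $\beta(S)\le K\leak(S)$,
then the system is $(A,K)$-sound.
\end{lemma}

\subsection{Conjunctions}

The \emph{$w$-th power} of a system of mass $T$ has ground set $X^w$ and the product measures
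$\beta^w$ and $\theta^w$. To sample an arc, choose $i\in\{1,\ldots,w\}$ uniformly, and draw
independently $x_j\sim\theta/T$ for $j<i$, an arc $(x_i,y_i)\sim\nu$, and $x_j\sim\beta$ for $j>i$.
The arc leads from $(x_1,\ldots,x_w)$ to the same tuple with $x_i$ replaced by $y_i$.

\begin{lemma}\label{lem:power}
If $Z$ is closed, then $Z^w$ is closed in the $w$-th power.
If the system is $(A,K)$-sound, then its $w$-th power is
$\bigl(A^w,\ wK\max\{1,AT\}^w\bigr)$-sound.
\end{lemma}

\subsection{Disjunctions}

We represent a disjunction by a finite multiset of elements of $X$, and write $+$ for multiset
union. For a measure $\lambda$ on $X$, a sample from $\Poi(\lambda)$ contains each $x$ an
independent Poisson number of times, with mean $\lambda(x)$.
For a $\{0,1\}$-valued function $f$ on multisets, define
\begin{align*}
  U_f(\sigma)&:=\{x: f(\sigma)=0,\ f(\sigma+x)=1\},\\
  D_f(\sigma)&:=\{x: f(\sigma)=1,\ f(\sigma+x)=0\},\\
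  \ell_f(\sigma)&:=\nu\{(x,y): f(\sigma+x)=1,\ f(\sigma+y)=0\}.
\end{align*}
Both $D_f$ and $\ell_f$ record failures of monotonicity.

\begin{lemma}\label{lem:poisson}
If the system is $(A,K)$-sound and $\xi\sim\Poi(r\beta)$ for some $r>0$, then every such $f$
satisfies
\[
  \Var f(\xi)\le\EX\Bigl[A\sqrt r\,\theta(U_f(\xi))+rK\,\ell_f(\xi)+r\,\beta(D_f(\xi))\Bigr].
\]
\end{lemma}

\section{Amplification to rare closed sets}\label{sec:amplify}

From now on, fix $c$ and an instance $(X,\beta,\rho,\nu,p,q)$ of $\CS_c$ of size $N$.
Constants hidden in $O(\cdot)$ may depend on $c$.
All our constructions are explicit, and we return to their running time in
Section~\ref{sec:finish}. The goal of this section is the following theorem.

\begin{theorem}\label{thm:rare}
For every integer $w\ge2$, the instance can be transformed into a system
$(X_*,\beta_*,\theta_*,\nu_*)$ of mass $1$, with $\log|X_*|\le w^{O(1)}\log N$, such that:
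\begin{itemize}
\item In the YES case, some closed set $Z_*$ has $\beta_*(Z_*)\ge2^{-w}$, and each of
$\beta_*(Z_*)$, $\theta_*(Z_*)$ and $\nu_*^+(Z_*)$ is at most $6\cdot2^{-w}$.
\item In the NO case, the system is $(3,w^{O(1)})$-sound.
\end{itemize}
\end{theorem}

Set $\eta:=1/(6w)$. We construct a sequence of systems, and write $\leak_i$ for the leak in the
$i$-th one. In the YES case, $Z$ denotes the closed set from Definition~\ref{def:source}.

\paragraph{Step 0: A multiplicative gap.}
Let $X_0:=X\cup\{\top\}$ for a new element $\top$, and let $\beta_0:=\beta$.
An arc of $\nu_0$ is drawn from $\nu$ with probability $\frac12$, and is otherwise $(x,\top)$ for
$x\sim\beta$. With $\zeta:=c^4/64$ and $\delta_\top$ denoting the unit mass at $\top$, let
\[
  \theta_0:=(1-\zeta)\,\frac{\beta+p\,\delta_\top}{2}+\zeta\,\frac pq\,\rho .
\]
The first term penalizes sets whose $\beta$-measure is far from $p$, about which the NO case
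promises nothing. The mass of this system is at most $2$.
In the YES case, $Z_0:=Z\cup\{\top\}$ is closed, with $\beta_0(Z_0)=p$ and $\theta_0(Z_0)\le p$.

\begin{claim}\label{clm:step0}
In the NO case, this system is $(A_0,2/c)$-sound for $A_0:=p^{-1/2}/(1+\zeta c/2)$.
\end{claim}
\begin{proof}
We use Lemma~\ref{lem:criterion}. Fix $S\subseteq X_0$ and let $b:=\beta_0(S)$.
If $\top\notin S$ or $\leak(S\cap X)>c$, then $b\le(2/c)\leak_0(S)$.
Assume that neither holds. We show that $\theta_0(S)\ge(1+\zeta c/2)\sqrt{bp}$.

If $|b-p|\ge c^2/2$, then
\[
  \frac{b+p}2-\sqrt{bp}=\frac{(b-p)^2}{2(\sqrt b+\sqrt p)^2}\ge\frac{c^4}{32}\ge2\zeta\sqrt{bp},
\]
and hence $\theta_0(S)\ge(1-\zeta)(1+2\zeta)\sqrt{bp}\ge(1+\zeta/2)\sqrt{bp}$.

Otherwise the NO promise applies and gives $\rho(S)\ge(1+c)q$.
Also $\sqrt{bp}\le(b+p)/2\le(1+c/4)p$, because $p\ge c$.
Thus $(p/q)\rho(S)\ge(1+c)p\ge(1+c/2)\sqrt{bp}$.
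Together with $(b+p)/2\ge\sqrt{bp}$, this proves the claim.
\end{proof}

\paragraph{Step 1: A short conjunction.}
Let $(X_1,\beta_1,\theta_1,\nu_1)$ be the $w_0$-th power of the previous system, where
$w_0=O(\log(1/\eta))$ is the least integer with $(1+\zeta c/2)^{w_0}\ge\eta^{-4}$.
Let $T_1$ be its mass and let $p_1:=p^{w_0}$. By Lemma~\ref{lem:power}:
\begin{itemize}
\item in the YES case, $Z_1:=Z_0^{w_0}$ is closed, with $\beta_1(Z_1)=p_1$ and
$\theta_1(Z_1)\le p_1$;
\item in the NO case, the system is $(A_1,K_1)$-sound with $A_1:=\eta^4/\sqrt{p_1}$.
\end{itemize}
Each of $1/p_1$, $T_1$ and $K_1$ is at most $2^{O(w_0)}=w^{O(1)}$.

\paragraph{Step 2: A disjunction.}
Let $r:=(\ln2)/p_1$ and $M:=\lceil r(1+T_1)/\eta\rceil$.
The set $X_2$ consists of the multisets over $X_1$ of size at most $M$, together with a new
element, again called $\top$, with which all larger multisets are identified.
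Draw $\tau\in[0,1]$ uniformly, and then independently
\[
  \xi\sim\Poi(r\beta_1),\qquad \omega\sim\Poi(\tau\eta r\,\theta_1),
  \qquad\text{and put}\quad\sigma:=\xi+\omega .
\]
Let $\beta_2$ be the law of $\xi$.
A sample from $\theta_2$ is $\top$ with probability $\eta$, and $\sigma$ otherwise.
An arc of $\nu_2$ has one of the following five types, chosen uniformly,
where $x$ and $y$ are independent of $(\xi,\omega)$:
\begin{enumerate}
\item $(\sigma+x,\ \sigma+y)$ for $(x,y)\sim\nu_1$;
\item $(\sigma,\ \sigma+x)$ for $x\sim\beta_1$;
\item $(\sigma,\ \sigma+x)$ for $x\sim\theta_1/T_1$;
\item $(\xi,\ \sigma)$;
\item $(\xi,\ \top)$.
\end{enumerate}

\begin{claim}\label{clm:step2yes}
In the YES case, some closed $Z_2\subseteq X_2$ has $\beta_2(Z_2)\ge\frac12$ and
$\beta_2(Z_2),\theta_2(Z_2)\le\frac12+3\eta$.
\end{claim}
\begin{proof}
Let $Z_2$ consist of $\top$ and the multisets that meet $Z_1$.
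It is closed, because $Z_1$ is closed and no arc decreases the size of a multiset.
The multiset $\xi$ meets $Z_1$ with probability $1-e^{-rp_1}=\frac12$, and $\omega$ meets it with
probability at most $\eta rp_1\le\eta$.
By Markov's inequality, $\Pr[|\sigma|>M]\le\eta$. The bounds follow.
\end{proof}

\begin{claim}\label{clm:step2no}
In the NO case, the system $(X_2,\beta_2,\theta_2,\nu_2)$ is $(1+6\eta,\ w^{O(1)})$-sound.
\end{claim}
\begin{proof}
Fix $S\subseteq X_2$, and let $f$ be its indicator, regarded as a function on all multisets.
Put $b:=\beta_2(S)$ and $\Lambda:=5\leak_2(S)$.
An arc of any one type leaves $S$ with probability at most $\Lambda$.
Let $g(\omega):=\EX_\xi f(\xi+\omega)$.
Apply Lemma~\ref{lem:poisson} to $f(\cdot+\omega)$ and average over $\omega$.
Using arcs of types 1 and 2, we get
\begin{equation}\label{eq:step2var}
  \EX\bigl[g(\omega)(1-g(\omega))\bigr]\le A_1\sqrt r\,\EX\theta_1(U_f(\sigma))+r(K_1+1)\Lambda .
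\end{equation}
By the Poisson differentiation formula \eqref{eq:poisson},
\[
  \frac{d}{d\tau}\EX[f(\sigma)\mid\tau]
  =\eta r\,\EX\bigl[\theta_1(U_f(\sigma))-\theta_1(D_f(\sigma))\bigm|\tau\bigr].
\]
The integral of the left-hand side over $[0,1]$ is at most $1$.
Using arcs of type 3, we conclude that $\EX\theta_1(U_f(\sigma))\le1/(\eta r)+T_1\Lambda$.

Next, $b(1-g)\le g(1-g)+\max\{b-g,0\}$, and arcs of type 4 give
$\EX\max\{b-g(\omega),0\}\le\Lambda$.
Combining these bounds with \eqref{eq:step2var}, and noting that $A_1/(\eta\sqrt r)\le2\eta^3$,
\begin{equation}\label{eq:step2}
  b\cdot\Pr[\sigma\notin S]\le2\eta^3+K_2\leak_2(S)
  \qquad\text{for some }1\le K_2\le w^{O(1)}.
\end{equation}

We now verify the condition of Lemma~\ref{lem:criterion}.
If $\top\notin S$, then $b\le5\leak_2(S)$ by arcs of type 5.
If $K_2\leak_2(S)>\eta^3$, then $b\le K_2\eta^{-3}\leak_2(S)$.
Assume that neither holds. If $b\le\eta^2$, then $\sqrt b\le\eta\le\theta_2(S)$.
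If $b>\eta^2$, then \eqref{eq:step2} gives $\Pr[\sigma\notin S]\le3\eta$, and so
$\theta_2(S)\ge1-3\eta$. As $\eta\le\frac16$, this implies $\sqrt b\le1\le(1+6\eta)\theta_2(S)$.
\end{proof}

\paragraph{Step 3: A long conjunction.}
Let $(X_*,\beta_*,\theta_*,\nu_*)$ be the $w$-th power of the system from Step 2.
Its mass is $1$, and $\log|X_*|\le w(M+1)\log(|X_1|+1)\le w^{O(1)}\log N$.
In the NO case it is $(3,w^{O(1)})$-sound by Lemma~\ref{lem:power} and Claim~\ref{clm:step2no},
since $(1+6\eta)^w\le e$.

In the YES case, $Z_*:=Z_2^w$ is closed and $\beta_*(Z_*)\ge2^{-w}$.
Under each of $\beta_*$, $\theta_*$ and $\nu_*^+$ (conditioned on the index $i$), at least $w-1$
coordinates are independent samples from $\beta_2$ or $\theta_2$.
By Claim~\ref{clm:step2yes}, the measure of $Z_*$ is thus at most
$(\frac12+3\eta)^{w-1}\le6\cdot2^{-w}$. This proves Theorem~\ref{thm:rare}. \qed

\section{$(\log n)^{1/3-\varepsilon}$-hardness for general demands}\label{sec:hard}

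We are ready to prove our main result.

\begin{theorem}\label{thm:main}
Fix $\varepsilon\in(0,\frac13)$, and suppose that $\SC$ or $st$-$\SC$ can be approximated within
factor $(\log n)^{1/3-\varepsilon}$ in deterministic quasi-polynomial time. Then:
\begin{enumerate}
\item[(a)] $\mathbf{NP}\subseteq\bigcap_{\gamma>0}\mathbf{BPTIME}(2^{m^\gamma})$.
\item[(b)] Given Theorem~\ref{thm:openai}, also
$\mathbf{NP}\subseteq\mathbf{DTIME}(2^{(\log m)^{O(1)}})$.
\end{enumerate}
Conclusion (a) holds for randomized approximation algorithms as well.
\end{theorem}

It is convenient to place capacities on directed arcs, with parallel arcs allowed.
The directions serve only to describe the construction:
$\fcap(f)$ counts every arc whose endpoints are separated by $f$, in either direction.
Call a cut $f$ \emph{monotone} if $f(s)=0$, $f(t)=1$, and $f(u)\le f(v)$ for every arc $(u,v)$ of
positive capacity. Recall that $\Delta(f)=|f(t)-f(s)|$.

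\subsection{The $st$-network}

Let $k\ge4$ be a power of $2$, and now set $r:=k^2$.
Take the system of Theorem~\ref{thm:rare} with $2^w=r$.
The vertices of the network $H$ are the multisets over $X_*$ of size at most $6r$, together with a
vertex $t$ with which all larger multisets are identified. The vertex $s$ is the empty multiset.
Hence
\begin{equation}\label{eq:sizeH}
  \log|V(H)|\le k^2(\log k)^{O(1)}\log N .
\end{equation}

\paragraph{Capacities.}
We define a random walk from $s$ to $t$. During the time interval $[0,1]$, it is driven by three
independent Poisson streams of arrivals, each of rate $r$. If the current multiset is $\sigma$:
\begin{itemize}
\item an arrival of the first stream draws $x\sim\beta_*$ and steps to $\sigma+x$;
\item an arrival of the second stream draws $x\sim\theta_*$ and steps to $\sigma+x$;
\item an arrival of the third stream draws $(x,y)\sim\nu_*$, steps to $\sigma+x$, and then
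immediately steps to $\sigma+y$.
\end{itemize}
At time $1$ the walk makes a final step to $t$.
For distinct $u,v\in V(H)$, the capacity of the arc $(u,v)$ is the expected number of steps from
$u$ to $v$.

\paragraph{Demands.}
Draw $\tau\in[0,1]$ uniformly, and then independently $\xi,\xi'\sim\Poi(\tau r\beta_*)$ and
$\omega\sim\Poi(\tau r(\theta_*+\nu_*^+))$.
The demand of a pair of distinct vertices is the probability that it equals
$\{\xi+\omega,\ \xi'+\omega\}$.
Observe that $\sigma:=\xi+\omega$ is distributed as the state of the walk at time $\tau$.

\begin{lemma}\label{lem:network}
Every cut $f$ of $H$ has $\fcap(f)\ge\Delta(f)$.
In the YES case, some monotone cut $f_*$ has $\fcap(f_*)=1$ and $\fdem(f_*)\ge e^{-21}$.
In the NO case, every cut satisfies
\begin{equation}\label{eq:network}
  \fdem(f)\le\frac6k\,\Delta(f)+K\bigl(\fcap(f)-\Delta(f)\bigr),
  \qquad\text{where }K=(\log k)^{O(1)}.
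\end{equation}
\end{lemma}

\begin{proof}
Fix a cut $f$. By complementing it, we may assume that $f(s)\le f(t)$.
Let $\up$ and $\down$ be the expected numbers of steps of the walk on which $f$ increases and
decreases, respectively. Then
\begin{equation}\label{eq:updown}
  \up+\down=\fcap(f),\qquad\up-\down=\Delta(f),
\end{equation}
which proves the first assertion.

In the YES case, let $f_*$ equal $1$ on $t$ and on the multisets that meet $Z_*$, and $0$ elsewhere.
This cut is monotone because $Z_*$ is closed, so $\fcap(f_*)=1$ by \eqref{eq:updown}.
A demand pair is separated whenever $\xi$ meets $Z_*$, while $\xi'+\omega$ avoids $Z_*$ and has
size at most $6r$. Given $\tau\ge\frac12$, these two events are independent.
The first has probability at least $1-e^{-1/2}$.
For the second, $\xi'+\omega$ avoids $Z_*$ with probability at least $e^{-18}$, and conditioned on
this, its expected size is at most $3r$. Therefore
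\[ \fdem(f_*)\ge\tfrac12\cdot(1-e^{-1/2})\cdot e^{-18}\cdot\tfrac12\ge e^{-21}. \]

In the NO case, the system is $(3,K_*)$-sound for some $K_*=(\log k)^{O(1)}$.
Apply Lemma~\ref{lem:poisson} to $f(\cdot+\omega)$, with rate $\tau r\le r$, to get
\[
  \fdem(f)=2\EX_{\tau,\omega}\bigl[\Var_\xi f(\xi+\omega)\bigr]
  \le6\sqrt r\,\EX\theta_*(U_f(\sigma))+2rK_*\EX\bigl[\ell_f(\sigma)+\beta_*(D_f(\sigma))\bigr].
\]
Each term counts steps of the walk.
Indeed, $r\EX\theta_*(U_f(\sigma))$ is the expected number of increasing steps made by the second
stream. Likewise, $r\EX\beta_*(D_f(\sigma))$ counts the decreasing steps of the first stream, and
$r\EX\ell_f(\sigma)$ counts the decreasing steps $\sigma+x\to\sigma+y$ of the third. Hence
\[ \fdem(f)\le\frac6k\cdot\up+2K_*\cdot\down . \]
Substituting \eqref{eq:updown} yields \eqref{eq:network} with $K=K_*+3$.
\end{proof}

\subsection{Recursive edge replacement}

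Let $H_0$ be a single arc $(s,t)$ of capacity $1$, with no demands.
To obtain $H_j$ from $H_{j-1}$, replace each arc $(u,v)$ of capacity $\kappa>0$ by a fresh copy of
$H$. The terminals of the copy are identified with $u$ and $v$, respectively, and all its
capacities and demands are multiplied by $\kappa$. The demands of $H_{j-1}$ are retained.
Our final instance is $G:=H_k$. It has at most $|V(H)|^{2k+1}$ vertices, so by \eqref{eq:sizeH},
\begin{equation}\label{eq:size}
  \log n\le k^3(\log k)^{O(1)}\log N .
\end{equation}

\begin{lemma}\label{lem:recursion}
In the YES case, $G$ has an $st$-separating cut $f$ with $\fcap(f)=1$ and $\fdem(f)\ge e^{-21}k$.
In the NO case, every cut $f$ of $G$ has $\fdem(f)\le(K+6)\,\fcap(f)$.
\end{lemma}

\begin{proof}
In the YES case, start from the monotone cut of $H_0$ and extend it one level at a time.
On the copy of $H$ replacing an arc $(u,v)$, use the constant function if $f(u)=f(v)$.
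Otherwise $f(u)=0$ and $f(v)=1$, and we use $f_*$.
The cut stays monotone and its capacity stays $1$, while each level adds at least $e^{-21}$ to the
separated demand.

In the NO case, a cut $f$ of $G$ restricts to a cut of each $H_j$.
Let $C_j$ be its capacity in $H_j$, and let $Q_j$ be the demand it separates among the demands
created at level $j$.
Summing the inequalities of Lemma~\ref{lem:network} over the copies of $H$ at level $j$, with
their multipliers $\kappa$, gives $C_{j-1}\le C_j$ and
\[ Q_j\le\frac6k\,C_{j-1}+K(C_j-C_{j-1}). \]
The last term telescopes, and so $\fdem(f)=\sum_{j=1}^kQ_j\le(6+K)\,C_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

We first address computability.
All oversized multisets were merged into one element, whose probabilities can be found by
complementation. Every capacity and demand of $G$ is therefore an explicit finite expression in
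the input weights, Poisson probabilities, and integrals $\int_0^1\tau^je^{-\lambda\tau}d\tau$.
These can be evaluated to additive error $e^{-22}/n^2$ in time
$\exp(k^3(\log k)^{O(1)}\log N)$.
We round capacities up and demands down, to non-negative rationals.
This preserves the NO case of Lemma~\ref{lem:recursion}, and in the YES case it leaves a cut with
capacity at most $2$ and demand at least $e^{-22}k$.

Thus, in the YES case some $st$-separating cut has sparsity $O(1/k)$, whereas in the NO case every
cut, $st$-separating or not, has sparsity at least $(\log k)^{-O(1)}$.
Choose $k=\Theta((\log N)^{1/\varepsilon})$. By \eqref{eq:size}, for large $N$,
\begin{equation}\label{eq:params}
  (\log n)^{1/3-\varepsilon}\le k^{(3+\varepsilon+o(1))(1/3-\varepsilon)}\le k^{1-2\varepsilon}.
\end{equation}
The assumed algorithm therefore distinguishes the two cases, and solves $\CS_c$ in time
$\exp(O((\log N)^B))$. Here $B$ depends on $\varepsilon$ and on the algorithm, but not on $c$,
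which affects only the factors $(\log k)^{O(1)}$.

By Proposition~\ref{prop:source}(a), 3SAT can now be solved in randomized time
$\exp(O(m^{\gamma B}))$ for every $\gamma>0$, which proves (a).
Part (b) follows in the same way from Proposition~\ref{prop:source}(b). \qed

\section{A lower bound for sum-of-squares}\label{sec:sos}

The degree-$D$ sum-of-squares relaxation of $\SC$ minimizes $C/Q$ over all $C\ge0$ and $Q>0$ for
which some degree-$D$ pseudo-expectation on Boolean variables $(f(v))_{v\in V}$ satisfies the
constraints $\fcap(f)=C$ and $\fdem(f)=Q$.
Its integrality gap is the minimum sparsity divided by this value.

\begin{theorem}\label{thm:sos}
For every fixed $\varepsilon\in(0,\frac13)$, there are arbitrarily large instances of $\SC$ on
which the sum-of-squares relaxation of degree $2^{(\log n)^{\Omega(\varepsilon)}}$ has integrality
gap at least $(\log n)^{1/3-\varepsilon}$.
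\end{theorem}

\begin{proof}
Take a random system of parity equations, each on three of $m$ variables, where the number of
equations is a sufficiently large constant times $m$.
With high probability, some pseudo-expectation of degree $\Omega(m)$ satisfies all the equations
\cite{Gri01,Sch08}.

In the spirit of Feige \cite{Fei02}, we form an instance of $\CS_c$ with $c=0.01$, $p=\frac14$ and
$q=\frac12$. The set $X$ consists of the $2m$ literals and, for each equation, the four triples of
literals that describe its satisfying assignments.
Let $\beta$ be uniform on triples and $\rho$ uniform on literals, and let a random arc lead from a
random triple to a random one of its literals.

This is a NO instance with high probability.
Indeed, a fixed set of at most a $0.51$ fraction of the literals contains in expectation less than
a $0.14$ fraction of the triples.
By Hoeffding's inequality and a union bound over $4^m$ sets, no such set contains more than a
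$0.15$ fraction. Hence $\rho(S)\le0.51$ and $\leak(S)\le c$ imply $\beta(S)\le0.15+3c<p-c$.

Construct $G$ from this instance, without rounding, and with $k$ as in Section~\ref{sec:finish}.
For an assignment $z$, let $Z(z)$ be the set of literals and triples that are true under $z$.
Our construction for the YES case turns $Z(z)$ into a cut $f_z$ of $G$.
(If $Z(z)$ is not closed, we may meet an arc with $f_z(u)=1$ and $f_z(v)=0$;
we then assign $0$ to the new vertices of its copy.)
Each value $f_z(v)$ depends on $k^{O(1)}$ variables, so substitution yields a pseudo-expectation of
degree $m/k^{O(1)}$ on the cut variables.

It remains to evaluate $\fcap(f_z)$ and $\fdem(f_z)$.
For a single sample from $\beta$, $\rho$ or $\nu$, the probability of each pattern of membership in
$Z(z)$ is a polynomial in $z$ of degree at most $3$.
Modulo the equations, this polynomial is a constant: a triple is true with probability $\frac14$,
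a literal (or the head of an arc) with probability $\frac12$, and no arc leaves $Z(z)$.

Unrolling the construction, both $\fcap(f_z)$ and $\fdem(f_z)$ are weighted sums of terms of the
following form: draw $k^{O(1)}$ independent samples from $\beta$, $\rho$ and $\nu$, and take the
expectation of a Boolean function of their membership patterns.
The weights and the functions depend only on $k$.
The number of samples is bounded because the contents of an oversized multiset are irrelevant.
By independence, each term is a polynomial of degree $k^{O(1)}$ in the single-sample probabilities.
Thus $\fcap(f_z)$ and $\fdem(f_z)$ are congruent to constants $C$ and $Q$ modulo the equations, in
degree $k^{O(1)}$, and these constants are the same for every system of equations.

Considering a satisfiable system, Lemma~\ref{lem:recursion} shows that $C=1$ and $Q\ge e^{-21}k$.
For the random system, the same lemma shows that all cuts have sparsity at least
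$(\log k)^{-O(1)}$. The theorem follows from \eqref{eq:params} and
$\log n\le(\log m)^{O(1/\varepsilon)}$.
\end{proof}

\section{Concluding remarks}

Our results leave open the correct exponent, between $1/3$ and $1/2$.
To obtain a gap of about $k$, the reduction spends about $k^2$ bits to describe a vertex of $H$,
and does so at each of $k$ levels.
The factor $k^2$ is of the order allowed by the $O(\sqrt{\log n})$-approximation, so the entire
loss comes from the recursion.
In terms of treewidth, the recursion is free: $G$ is glued from copies of $H$ along pairs of
vertices, so its treewidth $\mathrm{tw}$ is less than $|V(H)|$.
By \eqref{eq:sizeH}, the proof of Theorem~\ref{thm:main} thus also excludes approximation within
$(\log\mathrm{tw})^{1/2-\varepsilon}$.

The demands of $G$ lie at $k$ different scales, and the argument does not apply to uniform or
product demands. It would be interesting to know whether these cases are also hard to approximate
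within a power of $\log n$.

\appendix

\section{Deferred Proofs from Section~\ref{sec:basic}}\label{app:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:source}(a)]
Start from Theorem~\ref{thm:khot}, and let $X$ be the disjoint union of $R$ and the list of tuples.
Let $\rho$ be uniform on $R$ and $\beta$ uniform on the list, and let a random arc lead from a
random tuple to a random entry of it.
Set $q:=\frac12$ and $c:=(a-b)/(3d+2)$, and let $p$ be the smallest value of $\beta$ on a set that
is at least $a$.
If the formula is satisfiable, take the promised half of $R$ together with tuples of total measure
$p$ contained in it. This set is closed, so we have a YES instance.

Suppose the formula is unsatisfiable, and let $S$ satisfy $\leak(S)\le c$ and $\rho(S)<\frac12+c$.
Enlarge $S\cap R$, or pass to a uniformly random subset, to get a set of size $|R|/2$.
A tuple contained in $S\cap R$ is lost with probability at most $2dc$, so such tuples have measure
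at most $b+2dc$. The other tuples in $S$ have measure at most $d\leak(S)$.
Hence $\beta(S)\le b+3dc<p-c$, and we have a NO instance.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:source}(b)]
Let $(V,E)$ be the graph from Theorem~\ref{thm:openai}.
Round its weights up to multiples of $|V|^{-2}$, and add a loop so that the total weight is exactly
$W':=W+1$. The cut promised for a satisfiable formula now has weight at most $2$.

Let $X$ consist of $V$ and two new elements $e^\wedge,e^\vee$ for each edge $e$.
Below, $e=\{u,v\}$ is a random edge, chosen proportionally to its weight.
A random arc is one of $(e^\wedge,u)$, $(e^\wedge,v)$, $(u,e^\vee)$ and $(v,e^\vee)$, chosen
uniformly. With $\lambda:=a/8$, a sample from $\beta$ is $e^\wedge$ with probability $\lambda$, and
a uniformly random vertex otherwise. Define $\rho$ in the same way, using $e^\vee$.
Set $c:=\lambda/(3W')$.
The measure $\beta$ takes polynomially many values on sets, all multiples of a common unit.
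We output an instance for each multiple $p\in[a-\lambda,\,1-a+\lambda]$ of this unit, with
$q:=p+2\lambda/W'$.

If the formula is satisfiable, let $Y$ be one side of the promised cut.
Let $Z$ consist of $Y$, the elements $e^\wedge$ with $e\subseteq Y$, and the elements $e^\vee$ with
$e\cap Y\ne\emptyset$. Then $Z$ is closed and $\rho(Z)-\beta(Z)\le2\lambda/W'$, so the instance
with $p=\beta(Z)$ is a YES instance.

If it is unsatisfiable, let $S$ satisfy $\leak(S)\le c$ and $|\beta(S)-p|\le c$.
Each side of the cut defined by $S\cap V$ has at least an $a-3\lambda\ge a/2$ fraction of the
vertices, so this cut has weight at least $3$.
If none of the four arcs of $e$ leaves $S$, then
$\mathbf1_S(e^\vee)-\mathbf1_S(e^\wedge)\ge\mathbf1[e\text{ is cut}]$.
The remaining edges have probability at most $4c$, and violate this inequality by at most $2$.
Therefore $\rho(S)\ge p-c+\lambda(3/W'-8c)\ge q+c$.
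\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
The left-hand side of \eqref{eq:sound} is at most $\norm\varphi_2\sqrt{\beta(S)}$ by the
Cauchy--Schwarz inequality, and is also at most $\norm\varphi_\infty\beta(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:power}]
An arc of the power changes one coordinate along an arc of $\nu$, so $Z^w$ is closed whenever $Z$
is. For soundness, fix $S\subseteq X^w$ and $\varphi:X^w\to\R_{\ge0}$. For $0\le i\le w$, define
\[
  \varphi_i(x):=\Bigl(\EX_{x'_1,\ldots,x'_i\sim\beta}
  \varphi(x'_1,\ldots,x'_i,x_{i+1},\ldots,x_w)^2\Bigr)^{1/2},
  \qquad
  I_i:=\sum_{x\in S}(\theta^i\times\beta^{w-i})(x)\,\varphi_i(x).
\]
Then $I_0$ is the quantity we must bound, $I_w=\norm\varphi_2\,\theta^w(S)$, and
$\varphi_i\le\norm\varphi_\infty$ for all $i$.

Fix all coordinates except the $i$-th.
The $L_2(\beta)$ norm of $\varphi_{i-1}$ in this coordinate equals $\varphi_i$, which does not
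depend on $x_i$. Apply \eqref{eq:sound} in this coordinate, and sum over the other coordinates with
weights $\theta^{i-1}\times\beta^{w-i}$. This gives
\[ I_{i-1}\le A\,I_i+K\norm\varphi_\infty T^{i-1}L_i, \]
where $L_i$ is the probability that an arc of the power leaves $S$, conditioned on the choice of
index $i$. Iterating,
\[ I_0\le A^wI_w+K\norm\varphi_\infty\sum_{i=1}^w(AT)^{i-1}L_i, \]
and the lemma follows because $\sum_iL_i=w\leak(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
Write $\partial_xh(\sigma):=h(\sigma+x)-h(\sigma)$, and let $\xi_x$ be the multiplicity of $x$ in
$\xi$. For bounded $h$ and $\xi\sim\Poi(\lambda)$, the formula for the Poisson probabilities gives
\begin{equation}\label{eq:poisson}
  \frac{\partial}{\partial\lambda(x)}\EX h(\xi)=\EX\partial_xh(\xi),
  \qquad
  \EX\bigl[h(\xi)(\xi_x-\lambda(x))\bigr]=\lambda(x)\EX\partial_xh(\xi).
\end{equation}

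For $u\in[0,1]$, draw independently $\pi\sim\Poi(ur\beta)$ and $\pi',\pi''\sim\Poi((1-u)r\beta)$,
and put $F(u):=\EX[f(\pi+\pi')f(\pi+\pi'')]$. Then $\Var f(\xi)=F(1)-F(0)$.
Applying the first identity in \eqref{eq:poisson} to each of the three multisets and collecting
terms,
\begin{equation}\label{eq:Fprime}
  F'(u)=r\sum_x\beta(x)\EX\bigl[\partial_xf(\pi+\pi')\,\partial_xf(\pi+\pi'')\bigr]
  \le r\EX\sum_x\beta(x)\,\varphi_\pi(x)\,\bigl|\partial_xf(\pi+\pi')\bigr|,
\end{equation}
where $\varphi_\pi(x):=|\EX_{\pi''}\partial_xf(\pi+\pi'')|\le1$.

We next bound $\norm{\varphi_\pi}_2$, for $u<1$. With $\lambda:=(1-u)r\beta$, the random variables
$(\pi''_x-\lambda(x))/\sqrt{\lambda(x)}$, for $x$ in the support of $\beta$, are orthonormal and
have mean zero. Bessel's inequality and the second identity in \eqref{eq:poisson} give
\[
  \sum_x\lambda(x)\varphi_\pi(x)^2\le\Var_{\pi''}f(\pi+\pi'')\le\frac14,
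  \qquad\text{that is,}\qquad
  \norm{\varphi_\pi}_2\le\frac1{2\sqrt{(1-u)r}} .
\]

The multiset $\xi:=\pi+\pi'$ has law $\Poi(r\beta)$, and $x\mapsto|\partial_xf(\xi)|$ is the
indicator of $U_f(\xi)\cup D_f(\xi)$. Moreover, $\leak(U_f(\xi))\le\ell_f(\xi)$.
In \eqref{eq:Fprime}, bound the sum over $U_f(\xi)$ using \eqref{eq:sound}, and the sum over
$D_f(\xi)$ using $\varphi_\pi\le1$. We obtain
\[
  F'(u)\le\EX\Bigl[\frac{A\sqrt r}{2\sqrt{1-u}}\,\theta(U_f(\xi))+rK\,\ell_f(\xi)
  +r\,\beta(D_f(\xi))\Bigr].
\]
Integrating over $u\in[0,1]$ completes the proof.
\end{proof}

\end{document}
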